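\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\norm}{N}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lcm}{lcm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Cyclotomic fields with smooth class number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every finite set $S$ of primes, only finitely many cyclotomic
fields have a class number composed of primes in $S$. This extends a theorem of
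Horie, who treated $S=\{2\}$. More precisely, the relative class number of
$\Q(\zeta_n)$ has a prime factor larger than $(\log\log n)^{2-\eps}$ once $n$ is
large. For prime conductor $p$ we obtain $(\log p)^{2-\eps}$, and $p^{1-\eps}$
for almost all $p$. The results are unconditional and effective.
\end{abstract}

\maketitle

\section{Introduction}

For $n\geq 3$ let $h_n$ be the class number of the cyclotomic field
$\Q(\zeta_n)$. It is the product of the class number of the maximal real
subfield and an integer $h_n^-$, the \textit{relative class number}. Given a
finite set $S$ of primes, we call a positive integer \textit{$S$-smooth} if all
its prime factors belong to $S$. By the \textit{smooth class number problem} we
mean the question whether $h_n^-$ is $S$-smooth for only finitely many $n$. For
$S=\emptyset$ this is the finiteness part of the class number one problem, and it
follows from the growth of $h_n^-$. For any other $S$, growth alone gives no
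information.

The case $S=\emptyset$ was solved completely in 1976 by
Masley--Montgomery~\cite{MM}, after Uchida~\cite{Uchida} and Montgomery had dealt
with prime conductor. In 1977 Lehmer~\cite{Lehmer} studied the prime factors of
$h_p^-$ by writing it as a product of norms from the fields $\Q(\zeta_e)$ with
$e\mid p-1$. This produces prime \textit{powers} congruent to $1$ modulo $e$, but
it does not bound the primes themselves from below. In 1978
Washington~\cite{Wash78} proved that for fixed primes $\ell\neq p$ the $\ell$-part
of $h_{p^a}$ is bounded in $a$. Together with Iwasawa's formula for the $p$-part,
this answers the question when $n$ runs through the powers of a fixed prime. The
case $S=\{2\}$ was settled in 1989 by Horie~\cite{Horie89}, who showed that the
odd part of $h_n^-$ tends to infinity. In 2000 Amoroso--Dvornicich~\cite{AD}
proved that the exponent of the class group of $\Q(\zeta_n)$ tends to infinity,
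which still allows $h_n$ to be a power of $3$, say, for infinitely many $n$. We
know of no earlier answer for any set $S$ that contains an odd prime, even if $n$
is restricted to primes.

We solve the problem for all $S$. Write $P(N)$ for the greatest prime factor
of~$N$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an effectively computable $n_0(\eps)$ such that
\[ P(h_n^-)>(\log\log n)^{2-\eps}\qquad\text{for all } n\geq n_0(\eps). \]
The same bound holds for the relative class number of every CM-field containing
$\zeta_n$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $S$ be a finite set of primes. There are only finitely many $n$ for which
$h_n^-$ or $h_n$ is $S$-smooth, and they can be determined effectively. The
prime-to-$S$ part of $h_n^-$ tends to infinity with $n$.
\end{corollary}

The main difficulty is the case of prime conductor, for which we prove more.

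\begin{theorem}\label{thm:prime}
\hfill
\begin{enumerate}
\item For every $\eps>0$ there is an effectively computable $p_0(\eps)$ such that
$P(h_p^-)>(\log p)^{2-\eps}$ for all primes $p\geq p_0(\eps)$.
\item All but $O(x/(\log x)^2)$ primes $p\leq x$ satisfy
$P(h_p^-)>x\exp(-(\log\log x)^5)$.
\end{enumerate}
\end{theorem}

Both bounds are deduced from the following statement, which resembles Zsigmondy's
theorem on primitive divisors. Here $\omega(m)$ is the number of distinct prime
factors of $m$.

\begin{theorem}\label{thm:split}
Let $p$ be an odd prime and let $k\subseteq\Q(\zeta_{p-1})$ be an imaginary
cyclic field of degree $m$. If
\begin{equation}\label{eq:cond}
\frac{m}{2^{\omega(m)}}>\frac{6}{\log 5}\,\log p,
\end{equation}
then some prime factor of $h_p^-$ splits completely in $k$.
\end{theorem}

\begin{corollary}\label{cor:safe}
If $p\geq 47$ and $(p-1)/2$ are both prime, then $h_p^-$ has a prime factor
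congruent to $1$ modulo $p-1$.
\end{corollary}

The bound $47$ is best possible, because $h_{23}^-=3$.

Here is an overview of the proof. Both at the start and at the end, we detect
prime factors in a well-chosen subfield. A generalized Bernoulli number shows
that a prime ideal $\mathfrak p$ of $\Q(\zeta_{p-1})$ above $p$ is equivalent to
an integral ideal of norm dividing $h_p^-$. We take the norm of this relation to
the cyclic subfield $k$. In the group ring of $\Gal(k/\Q)$ there is an element
with only $2^{\omega(m)}$ terms which annihilates every prime ideal with
non-trivial decomposition group. If no prime factor of $h_p^-$ splits completely
in $k$, applying this element leaves a number supported on a few primes above
$p$. Since $k$ is a CM-field, all conjugates of this number lie on the unit
circle. Its height is therefore very small, which contradicts a theorem of
Amoroso--Dvornicich. To obtain Theorem~\ref{thm:prime}, we then find a field $k$
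in which no small prime splits completely. Finally, a divisibility theorem of
Horie and Okazaki reduces an arbitrary conductor to its prime power factors.

The use of height bounds to exclude short relations between the conjugates of a
split prime is due to Amoroso--Dvornicich~\cite{AD} (see also~\cite{Amoroso}).
Plans~\cite{Plans} applied it to the same ideal $\mathfrak p$ in his solution of
Noether's problem for cyclic groups of prime order. What we add is the link with
the factorization of $h_p^-$, and the choice of the subfield and of the
annihilator. For prime power conductor we descend to a decomposition field, as is
done by Washington~\cite{Wash78} and Horie~\cite{Horie07}. We include a short
proof, because we need a bound that is uniform in the prime.

\subsection*{Outline}
Section~\ref{sec:prelim} contains the results that we quote and a lemma on
Bernoulli numbers. Theorem~\ref{thm:split} and Corollary~\ref{cor:safe} are
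proved in Section~\ref{sec:construct}. Prime and prime power conductors are
treated in Sections~\ref{sec:prime} and~\ref{sec:power}, and the two cases are
combined in Section~\ref{sec:general}. Section~\ref{sec:note} describes the
limits of the method.

\subsection*{Notation}
The letters $p$, $\ell$, $r$ denote primes, and $q$ denotes a prime power greater
than~$1$. We put $P(1)=1$. We write $\varphi$ for Euler's function and $\tau$ for
the divisor function, and we often use that
$2^{\omega(m)}\leq\tau(m)\ll_\delta m^\delta$ for every $\delta>0$. All implied
constants are effective. The absolute norm of an element or ideal is denoted by
$\norm$, and the absolute logarithmic Weil height by $\hgt$.

For $d\geq3$ we identify $G_d=(\Z/d\Z)^\times$ with $\Gal(\Q(\zeta_d)/\Q)$. Given
a prime $\ell$, write $d=\ell^ad'$ with $\ell\nmid d'$, and let $g_\ell\in G_d$
be the class that is $\ell$ modulo $d'$ and $1$ modulo $\ell^a$. It lies in the
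decomposition group of $\ell$. Its order $f_\ell(d)$ is the order of $\ell$
modulo $d'$. For a character $\psi$ of $G_d$ let $k_\psi$ be the fixed field of
$\ker\psi$. This is a cyclic field whose degree is the order of $\psi$, and it is
imaginary if $\psi$ is odd. If $\ell$ splits completely in $k_\psi$, then
$\psi(g_\ell)=1$.

\section{Preliminaries}\label{sec:prelim}

For a CM-field $F$ with maximal real subfield $F^+$ we write
$h_F^-=h_F/h_{F^+}$. The first result that we need is due to
Horie~\cite{Horie92} for abelian fields and to Okazaki in general.

\begin{theorem}[{\cite[Theorem 1]{Okazaki}}]\label{thm:okazaki}
If $E\subseteq F$ are CM-fields, then $h_E^-$ divides $4h_F^-$.
\end{theorem}

The second is the height bound of Amoroso--Dvornicich.

\begin{theorem}[\cite{AD}]\label{thm:AD}
If $\gamma\neq0$ lies in an abelian extension of $\Q$ and is not a root of unity,
then $\hgt(\gamma)\geq(\log5)/12$.
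\end{theorem}

For an odd primitive Dirichlet character $\chi$ of conductor $f$ put
$B_{1,\chi}=\frac1f\sum_{x=1}^{f}x\chi(x)$. For a prime power $q>2$, the class
number formula \cite[Theorem 4.17, Corollary 4.13]{Wash97} reads
\begin{equation}\label{eq:cnf}
h_q^-=\lcm(2,q)\prod_{\chi}\Bigl(-\frac12B_{1,\chi}\Bigr),
\end{equation}
where $\chi$ runs through the odd primitive characters of conductor dividing $q$.
We have $|B_{1,\chi}|=\sqrt f\,|L(1,\chi)|/\pi$ by \cite[Theorem 4.9]{Wash97}. If
$\chi$ is not real, then $|L(1,\chi)|\gg1/\log f$ by \cite[Theorem 11.4]{MV}, and
hence
\begin{equation}\label{eq:lower}
|B_{1,\chi}|\gg\frac{\sqrt f}{\log f}.
\end{equation}

The next lemma is a form of the classical factorization of $h_p^-$ (compare
\cite{Lehmer}).

\begin{lemma}\label{lem:beta}
Let $p$ be an odd prime and $K=\Q(\zeta_{p-1})$. There are $\beta\in K^\times$, a
prime ideal $\mathfrak p$ of $K$ above $p$ and an integral ideal $\mathfrak a$ of
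$K$ such that
\[ \beta\OO_K=\mathfrak a\mathfrak p^{-1}\qquad\text{and}\qquad
\norm(\mathfrak a)\mid h_p^-. \]
\end{lemma}

\begin{proof}
Let $g$ be a primitive root modulo $p$. A character modulo $p$ of order $e$ is
odd if and only if $(p-1)/e$ is odd. All such $e$ are even, exactly one of them
is a power of $2$, and the characters of a given order form one Galois orbit. For
each such $e$ choose a character $\chi$ of order $e$ and define
$\beta_e\in\Q(\zeta_e)$ by
\[
\beta_e=\begin{cases}
\frac12(1-\chi(g))B_{1,\chi}&\text{if $e$ is a power of $2$,}\\[2pt]
\frac12B_{1,\chi}&\text{otherwise.}
\end{cases}
\]
The number $1-\chi(g)$ has norm $2$ in the first case and is a unit in the
second. Thus~\eqref{eq:cnf} gives
\begin{equation}\label{eq:factor}
h_p^-=p\prod_e\,\bigl|\norm_{\Q(\zeta_e)/\Q}(\beta_e)\bigr|.
\end{equation}

Clearly $\beta_e$ is integral at the primes not dividing $2p$. Put
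$T=\sum_{0<x<p/2}\chi(x)$. Since $\chi$ is odd, we have
\[ pB_{1,\chi}=\sum_{0<x<p/2}(2x-p)\chi(x)\equiv T\pmod 2. \]
Multiplication by $g$ permutes the classes of $0<x<p/2$ up to sign, so
$\chi(g)T\equiv T\pmod 2$. Therefore $\frac12(1-\chi(g))B_{1,\chi}$ is integral
at the primes above $2$, and so is $\beta_e$.

The prime $p$ splits completely in $\Q(\zeta_e)$. The primes $\mathfrak q$ above
it correspond bijectively to the elements $j$ of order $e$ in $\Z/(p-1)\Z$, by
the rule $\chi(x)\equiv x^j\pmod{\mathfrak q}$. Now
$pB_{1,\chi}\equiv\sum_{x=1}^{p-1}x^{j+1}\pmod{\mathfrak q}$, and this sum is
$-1$ modulo $p$ if $j=-1$ and $0$ otherwise. Hence $\beta_e$ is an algebraic
integer for $e<p-1$, while $\beta=\beta_{p-1}$ has exactly one pole
$\mathfrak p$, which is simple. The ideal $\mathfrak a=\beta\mathfrak p$ is
integral of norm $p\,|\norm(\beta)|$, and this divides $h_p^-$
by~\eqref{eq:factor}.
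\end{proof}

We also record an elementary fact.

\begin{lemma}\label{lem:phi}
Every positive integer is equal to $\varphi(q)$ for at most two prime powers $q$.
\end{lemma}

\begin{proof}
If $q$ is prime, then $q=\varphi(q)+1$. If $q=r^a$ with $a\geq2$, then
$r=P(\varphi(q))$, and $a$ is determined by $r$ and $\varphi(q)$.
\end{proof}

\section{Constructing prime factors of the relative class number}
\label{sec:construct}

Throughout this section $p$ is an odd prime and $K=\Q(\zeta_{p-1})$. We begin
with a quantitative version of Theorem~\ref{thm:split}.

\begin{proposition}\label{prop:key}
Let $k\subseteq K$ be an imaginary cyclic field of degree $m$, and assume that
$p\nmid h_p^-$. Let $M$ be the largest divisor of $h_p^-$ all of whose prime
factors split completely in $k$. Then
\[ \log(pM)\geq\frac{\log5}{6}\cdot\frac{m}{2^{\omega(m)}}. \]
\end{proposition}

\begin{proof}
Take $\beta$, $\mathfrak a$ and $\mathfrak p$ from Lemma~\ref{lem:beta}, and put
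$\alpha=\norm_{K/k}(\beta)$. Then
\[ \alpha\OO_k=\mathfrak b\,\mathfrak q^{-1}, \]
where $\mathfrak q$ is a prime ideal of norm $p$ and $\mathfrak b$ is an integral
ideal with $\norm(\mathfrak b)\mid h_p^-$. In particular $\mathfrak b$ is prime
to $p$. Write $\mathfrak b=\mathfrak b_1\mathfrak b_2$, where $\mathfrak b_1$
collects the prime ideals above rational primes that split completely in $k$.
Then $\norm(\mathfrak b_1)\mid M$.

Let $\Gamma=\Gal(k/\Q)$. For every prime $r\mid m$ choose $\sigma_r\in\Gamma$ of
order $r$. As $\Gamma$ is cyclic and $k$ is imaginary, $\sigma_2$ is complex
conjugation. Consider
\[ \theta=\prod_{r\mid m}(1-\sigma_r)\in\Z[\Gamma]
\qquad\text{and}\qquad\gamma=\alpha^\theta. \]
The $2^{\omega(m)}$ group elements in the expansion of $\theta$ have distinct
orders. So $\theta=\theta^+-\theta^-$, where $\theta^+$ and $\theta^-$ are sums
over disjoint subsets of $\Gamma$ of size $2^{\omega(m)-1}$, and the identity
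occurs in $\theta^+$.

A prime ideal $\mathfrak l$ dividing $\mathfrak b_2$ has non-trivial
decomposition group. Since $\Gamma$ is cyclic, this group contains some
$\sigma_r$, and therefore $\mathfrak l^\theta=\OO_k$. It follows that
\begin{equation}\label{eq:gamma}
\gamma\OO_k=\bigl(\mathfrak b_1^{\theta^+}\mathfrak q^{\theta^-}\bigr)
\bigl(\mathfrak b_1^{\theta^-}\mathfrak q^{\theta^+}\bigr)^{-1}.
\end{equation}
The conjugates of $\mathfrak q$ are pairwise distinct and $\mathfrak b_1$ is
prime to $p$. Hence $\gamma$ has valuation $-1$ at $\mathfrak q$, and it is not a
root of unity.

Since $(1+\sigma_2)\theta=0$, we have $\gamma\overline\gamma=1$. As $k$ is
abelian, all conjugates of $\gamma$ have absolute value $1$. So only the
denominator of $\gamma$ contributes to its height, and \eqref{eq:gamma} yields
\[ \hgt(\gamma)\leq\frac1m\log\norm\bigl(\mathfrak b_1^{\theta^-}
\mathfrak q^{\theta^+}\bigr)\leq\frac{2^{\omega(m)-1}}{m}\log(pM). \]
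The claim follows from Theorem~\ref{thm:AD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
The prime $p$ splits completely in $k$, so we may assume that $p\nmid h_p^-$.
Then Proposition~\ref{prop:key} and~\eqref{eq:cond} give $M>1$.
\end{proof}

The simplest choice of $k$ is a field of prime power conductor.

\begin{corollary}\label{cor:zsig}
Let $\eps>0$ and let $p$ be large in terms of $\eps$. If a prime power
$q\geq(\log p)^{1+\eps}$ divides $p-1$, then $P(h_p^-)\geq q/2-1$. If $q$ is odd,
then $h_p^-$ has a prime factor congruent to $1$ modulo $q$.
\end{corollary}

\begin{proof}
If $q$ is odd, let $k=\Q(\zeta_q)$. The primes that split completely in $k$ are
those congruent to $1$ modulo $q$. If $q\geq8$ is a power of $2$, let $k$ be the
subfield of $\Q(\zeta_q)$ fixed by the involution $q/2-1\in G_q$. It is imaginary
and cyclic of degree $q/4$, and the primes that split completely in it are
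congruent to $1$ or $q/2-1$ modulo $q$. In both cases $m=[k:\Q]\geq q/4$. Thus
$m/2^{\omega(m)}\gg_\eps(\log p)^{1+\eps/2}$, and Theorem~\ref{thm:split}
applies.
\end{proof}

When $(p-1)/2$ is prime, the field $K$ is itself cyclic and everything can be
made explicit.

\begin{proof}[Proof of Corollary~\ref{cor:safe}]
The field $K$ has degree $m=(p-3)/2$. A prime that splits completely in $K$ is
congruent to $1$ modulo $(p-1)/2$ and odd, so it is congruent to $1$ modulo
$p-1$. Condition~\eqref{eq:cond} for $k=K$ reads
\[ \Phi(m):=\frac{m}{\log(2m+3)}>\frac{6}{\log5}\,2^{\omega(m)},
\qquad\text{where}\quad\frac6{\log5}<3.729. \]
The function $\Phi$ is increasing, with $\Phi(82)>16$, $\Phi(176)>29.9$ and
$\Phi(400)>59.7$. So the condition holds if $\omega(m)\leq2$ and $m\geq82$, if
$\omega(m)=3$ and $m\geq176$, and if $\omega(m)=4$ and $m\geq400$. It also holds
whenever $\omega(m)\geq5$, because then $m\geq2310\cdot13^{\omega(m)-5}$, while
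$\Phi(2310)>270$ and $\Phi(13x)>2\Phi(x)$ for $x\geq1$.

The even integers $m<400$ with $\omega(m)=4$ are $210$, $330$ and $390$, and
$2m+3$ is composite for each of them. The values $82\leq m<176$ for which $m+1$
and $2m+3$ are prime are $82$, $88$, $112$, $130$ and $172$, and only $130$ has
three prime factors. This leaves $p=263$ and the primes $p\in\{47,59,83,107\}$,
for which $m<82$. For these, Table~\ref{tab:safe} gives a suitable prime factor,
taken from the published factorizations (see \cite{LM} and the tables
in~\cite{Wash97}).
\end{proof}

\begin{table}[htbp]
\caption{A prime factor $\ell\equiv1\pmod{p-1}$ of $h_p^-$ in the remaining
cases.}\label{tab:safe}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$p$ & $47$ & $59$ & $83$ & $107$ & $263$\\\hline
$\ell$ & $139$ & $59$ & $279405653$ & $743$ & $263$\\\hline
\end{tabular}
\end{table}

\section{Prime conductor}\label{sec:prime}

In view of Theorem~\ref{thm:split}, we look for an odd character $\psi$ of
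$G_{p-1}$ of large order such that $\psi(g_\ell)\neq1$ for all small primes
$\ell$.

\subsection{All primes}
Corollary~\ref{cor:zsig} deals with the case that $p-1$ has a large prime power
factor. In the opposite case, every small prime has large order modulo $p-1$.

\begin{lemma}\label{lem:order}
Let $0<\eps\leq1/2$ and let $p$ be large in terms of $\eps$. Put $t=\log p$ and
$z=t^{2-\eps}$. If every prime power dividing $p-1$ is at most $3z$, then
$f_\ell(p-1)\geq t^{10}$ for all primes $\ell\leq z$.
\end{lemma}

\begin{proof}
Write $p-1=\ell^ad'$ with $\ell\nmid d'$, and put $f=f_\ell(p-1)$. Since
$\ell^a\leq3z$, we have $\log d'\geq t/2$. Let $q$ run through the prime powers
that exactly divide $d'$. The order of $\ell$ modulo $q$ divides both $f$ and
$\varphi(q)$. For $e\mid f$, let $A_e$ be the sum of $\log q$ over those $q$ for
which this order is~$e$.

The product of these $q$ divides $\ell^e-1$, so $A_e\leq e\log(3z)$. By
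Lemma~\ref{lem:phi}, at most $6z/e$ prime powers $q\leq3z$ satisfy
$e\mid\varphi(q)$, so also $A_e\leq(6z/e)\log(3z)$. The geometric mean of the two
bounds is $\sqrt{6z}\,\log(3z)$. Therefore
\[ \frac t2\leq\log d'=\sum_{e\mid f}A_e\leq\tau(f)\sqrt{6z}\,\log(3z). \]
For large $p$ this gives $\tau(f)\geq t^{\eps/3}$. As
$\tau(f)\ll_\eps f^{\eps/40}$, we obtain $f\gg_\eps t^{40/3}$, which proves the
claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}\,(1)]
We may assume that $\eps\leq1/2$. Keep the notation of Lemma~\ref{lem:order}, and
suppose that $P(h_p^-)\leq z$ for some large $p$. Since $z\geq t^{3/2}$,
Corollary~\ref{cor:zsig} shows that every prime power dividing $p-1$ is at most
$3z$. Hence $g_\ell\in G_{p-1}$ has order at least $t^{10}$ for every prime
$\ell\leq z$.

The odd characters of $G_{p-1}$ form a coset of the character group of
$G_{p-1}/\{\pm1\}$, and the image of $g_\ell$ in this quotient has order at least
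$t^{10}/2$. So as $\psi$ runs through the odd characters, $\psi(g_\ell)$ takes at
least $t^{10}/2$ values, each equally often. There are at most $t^4$ roots of
unity of order at most $t^2$. Thus the proportion of odd $\psi$ for which
$\psi(g_\ell)$ has order at most $t^2$ does not exceed $2t^{-6}$.

There are fewer than $t^2$ primes $\ell\leq z$. Hence there is an odd character
$\psi$ such that $\psi(g_\ell)$ has order greater than $t^2$ for all of them. The
field $k_\psi$ has degree $m>t^2$, so it satisfies~\eqref{eq:cond}, and no prime
$\ell\leq z$ splits completely in it. By Theorem~\ref{thm:split} we get
$P(h_p^-)>z$, a contradiction.
\end{proof}

\subsection{Almost all primes}
For most $d$ the group $G_d$ is close to cyclic; see~\cite{EPS} for precise
results. We need only a crude form of this fact, but with an exceptional set that
is small compared with the set of primes. We prove what we need directly.

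\begin{lemma}\label{lem:almost}
Let $x$ be large and put $y=x\exp(-(\log\log x)^5)$. For all but
$O(x/(\log x)^2)$ integers $d\leq x$, there is an odd character $\psi$ of $G_d$
of order at least $x^{1/3}$ such that $\psi(g_\ell)\neq1$ for all primes
$\ell\leq y$.
\end{lemma}

\begin{proof}
Put $s=\log\log x$, $T=(\log x)^4$ and $J=2\exp(50s^3)$. We discard three sets of
integers $d\leq x$, each of size $O(x/(\log x)^2)$.

\begin{enumerate}
\item[(a)] \textit{Those with $d\leq\sqrt x$ or $\omega(d)>5s$.} The bound on
their number follows from $\sum_{d\leq x}2^{\omega(d)}\ll x\log x$ and
$2^{5s}>(\log x)^3$.

\item[(b)] \textit{Those divisible by coprime prime powers $q$, $q'$ with
$\gcd(\varphi(q),\varphi(q'))>T$.} By Lemma~\ref{lem:phi}, their number is at
most
\[ x\sum_{e>T}\Bigl(\sum_{q\leq x,\ e\mid\varphi(q)}\frac1q\Bigr)^2
\leq x\sum_{e>T}\Bigl(\frac{2(1+\log x)}{e}\Bigr)^2\ll\frac{x}{(\log x)^2}. \]

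\item[(c)] \textit{Those with $\omega(d)\leq5s$ and $f_\ell(d)\leq J$ for some
prime $\ell\leq y$.} Such a $d$ is of the form $\ell^ad'$, where
$d'\mid\ell^j-1$ for some $1\leq j\leq J$. There are at most $2yJ\log x$ triples
$(\ell,j,a)$. At most $2J\log x$ prime powers divide $\ell^j-1$, and $d'$ is a
product of at most $5s$ of them. So the number of these $d$ is at most
\[ 2yJ\log x\,(1+2J\log x)^{5s}=y\exp(O(s^4))\ll\frac{x}{(\log x)^2}. \]
\end{enumerate}

Let $d$ be one of the remaining integers, let $q_1,\dotsc,q_v$ be the prime
powers exactly dividing it, and let $\lambda$ be the exponent of $G_d$. Then
$2\lambda\geq\lcm(\varphi(q_1),\dotsc,\varphi(q_v))$. For any positive integers
$n_1,\dotsc,n_v$, the quotient $n_1\dotsm n_v/\lcm(n_1,\dotsc,n_v)$ divides
$\prod_{i<j}\gcd(n_i,n_j)$, as one checks one prime at a time. By (a) and (b) we
conclude that
\[ \frac{\varphi(d)}{\lambda}\leq2\,T^{(5s)^2/2}=J. \]
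In particular $\lambda\geq\varphi(d)/J\geq x^{1/3}$.

The odd characters of $2$-power order form the non-trivial coset of a subgroup of
index $2$ in the Sylow $2$-subgroup of the character group. They therefore
generate this Sylow subgroup, and the order of one of them is equal to its
exponent. Multiplying this character by a character of largest possible odd
order, we obtain an odd character $\psi$ of order $\lambda$. Its kernel has at
most $J$ elements. By (c), it does not contain $g_\ell$ for any prime
$\ell\leq y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}\,(2)]
Let $p\leq x$ be a prime such that $d=p-1$ is not one of the exceptions in
Lemma~\ref{lem:almost}, and let $\psi$ be the character found there. The field
$k_\psi$ has degree at least $x^{1/3}$, so it satisfies~\eqref{eq:cond} for large
$x$. No prime $\ell\leq y$ splits completely in it. Hence $P(h_p^-)>y$ by
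Theorem~\ref{thm:split}.
\end{proof}

\section{Prime power conductor}\label{sec:power}

We next bound the powers of a given prime $p$ that can occur in the conductor.
The point is that small primes do not split in the upper layers of the
$p$-cyclotomic tower. A Bernoulli number without large prime factors is then
divisible by an ideal of large norm which comes from a low layer. This ideal must
divide each of its coordinates over that layer, and these are too small.

\begin{proposition}\label{prop:power}
There is an effective absolute constant $C\geq1$ with the following property. If
$q>2$ is a power of the prime $p$ and $y\geq\max(3,P(h_q^-))$, then
\[ \log q\leq C\,p\log y. \]
\end{proposition}

\begin{proof}
Write $q=p^{b+1}$ if $p$ is odd and $q=2^{b+2}$ if $p=2$, so that
$q\leq2p^{b+1}$. Let $c$ be the largest integer with $p^c\leq y^p$. Since
$p^2\leq3^p$, we have $c\geq2$. If $b\leq c$, then $q\leq2py^p$ and we are done.
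So assume that $b>c$, and put
\[ K=\Q(\zeta_d),\quad d=(p-1)p^b,\qquad K'=\Q(\zeta_{d'}),\quad d'=(p-1)p^c. \]
The extension $K/K'$ is unramified outside $p$ and has degree
\begin{equation}\label{eq:t}
t=p^{b-c}\geq\frac{q}{2py^p}.
\end{equation}
Let $S$ consist of $p$ and the primes up to $y$.

\smallskip\noindent\textit{Step 1. For every $\ell\in S$, the decomposition group
of $\ell$ in $G_d$ contains $\Gal(K/K')$.}
The group $\Gal(K/K')$ consists of the classes congruent to $1$ modulo $d'$, so
it lies in the inertia group of $p$. Now let $\ell\neq p$. Put
$e=(p-1)\varphi(p-1)$ if $p$ is odd, and $e=2$ if $p=2$. Then $g_\ell^e$ is
congruent to $1$ modulo $p-1$ and to $\ell^e$ modulo $p^b$. Let $p^u$ exactly
divide $\ell^e-1$.

If $p$ is odd, then $p\nmid\varphi(p-1)$. Hence $p^u$ exactly divides
$\ell^{p-1}-1$, and $1\leq u\leq c$. If $p=2$, then $8\leq2^u<y^2$, so
$3\leq u\leq c$. In both cases $g_\ell^e$ generates the group of all classes
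congruent to $1$ modulo $(p-1)p^u$, and this group contains $\Gal(K/K')$.

\smallskip\noindent\textit{Step 2. An ideal of $K'$ of large norm.}
Let $\chi$ be an odd character modulo $q$ of order $d$. It is primitive and not
real, and the same holds for its Galois conjugates. Put $B=B_{1,\chi}\in K$. All
factors in~\eqref{eq:cnf} are integral at the primes not dividing $2p$, and
$h_q^-$ is $S$-smooth. Hence $B$ is a unit at all primes that do not lie
above~$S$.

By Step~1, every prime $\mathfrak l'$ of $K'$ above $S$ lies below exactly one
prime $\mathfrak l$ of $K$. Let $e_{\mathfrak l}$ be the ramification index of
$\mathfrak l$ over $\mathfrak l'$, and define the fractional ideal
\[ \mathfrak a=\prod_{\mathfrak l'}
\mathfrak l'^{\,\lfloor v_{\mathfrak l}(B)/e_{\mathfrak l}\rfloor} \]
of $K'$. We have $e_{\mathfrak l}=1$ unless $\mathfrak l\mid p$, and
$e_{\mathfrak l}\leq v_{\mathfrak l}(p)$ if $\mathfrak l\mid p$. Therefore
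$B\OO_K=\mathfrak a\mathfrak c$, where $\mathfrak c$ is an integral ideal
dividing $p\OO_K$. Applying~\eqref{eq:lower} to all conjugates of $\chi$, we get
\begin{equation}\label{eq:big}
\norm(\mathfrak a)^{1/[K':\Q]}\geq\frac1p\,|\norm(B)|^{1/[K:\Q]}
\gg\frac{\sqrt q}{p\log q}.
\end{equation}

\smallskip\noindent\textit{Step 3. A small non-zero element of $\mathfrak a$.}
Let $g=2$ if $p$ is odd, and $g=3$ if $p=2$. The number
\[ \delta=(g-\overline\chi(g))B
=\sum_{x=1}^{q-1}\Bigl\lfloor\frac{gx}{q}\Bigr\rfloor\chi(x) \]
is a non-zero element of $\mathfrak a\OO_K$. We sort the terms by the coset of
$\chi(x)$ modulo the $d'$-th roots of unity. This gives
$\delta=\sum_{j=0}^{t-1}\delta_j\zeta_d^{\,j}$, where each $\delta_j\in K'$ is a
sum of $\varphi(q)/t$ roots of unity with coefficients in $\{0,1,2\}$.

The elements $1,\zeta_d,\dotsc,\zeta_d^{\,t-1}$ form a basis of $\OO_K$ over
$\OO_{K'}$. Hence $\mathfrak a\OO_K=\bigoplus_j\mathfrak a\,\zeta_d^{\,j}$, and
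all $\delta_j$ lie in $\mathfrak a$. At least one of them is non-zero, and its
conjugates have absolute value at most $2q/t$. By~\eqref{eq:t} we obtain
\[ \norm(\mathfrak a)^{1/[K':\Q]}\leq\frac{2q}{t}\leq4py^p. \]
Comparing this with~\eqref{eq:big} gives
$\sqrt q/\log q\ll p^2y^p\leq y^{2p}$. Thus $q\ll y^{6p}$, and the claim follows.
\end{proof}

\section{Smooth class number problem for arbitrary conductor}\label{sec:general}

It remains to pass from the subfields of prime power conductor to the whole
field.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps\leq1$, and we put $\eta=\eps/2$. Let $F$ be a CM-field
containing $\zeta_n$ and let $y=\max(3,P(h_F^-))$. For every prime power $q>2$
dividing $n$, the field $\Q(\zeta_q)$ is a CM-subfield of $F$. So
Theorem~\ref{thm:okazaki} gives $P(h_q^-)\leq y$.

We use this twice. First, by Theorem~\ref{thm:prime}\,(1), every prime $p$
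dividing $n$ satisfies
\[ p\leq X:=\max\bigl(p_0(\eta),\ \exp(y^{1/(2-\eta)})\bigr). \]
Second, by Proposition~\ref{prop:power}, the power $q$ of $p$ that exactly
divides $n$ satisfies $\log q\leq Cp\log y$; for $q=2$ this is trivial. Summing
over $p$, we find
\[ \log n\leq CX^2\log y,\qquad\text{and hence}\qquad
\log\log n\ll_\eps y^{1/(2-\eta)}. \]
Thus $y\gg_\eps(\log\log n)^{2-\eps/2}$. For $n$ beyond an effective bound this
exceeds both $3$ and $(\log\log n)^{2-\eps}$. Then $y=P(h_F^-)$, and the theorem
follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $h_n$ is $S$-smooth, then so is its divisor $h_n^-$. Theorem~\ref{thm:main}
bounds the $n$ for which $h_n^-$ is $S$-smooth, effectively in terms of $S$, and
the finitely many remaining class numbers can be computed. Finally, once
$P(h_n^-)$ exceeds all elements of $S$, it divides the prime-to-$S$ part of
$h_n^-$.
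\end{proof}

\section{A note on the bounds}\label{sec:note}

The factorizations in~\cite{LM} suggest that $P(h_p^-)$ grows much faster than
any power of~$p$, so our bounds are presumably far from the truth. They rest on
the existence of a prime factor that splits completely in a subfield of
$\Q(\zeta_{p-1})$. As $p$ itself has this property, Theorem~\ref{thm:split} alone
cannot give a bound beyond $p$. Theorem~\ref{thm:prime}\,(2) reaches this limit
up to a factor $p^{o(1)}$.

We do not prove that $h_p^-$ has a prime factor congruent to $1$ modulo $p-1$ for
all large $p$. The proof of Proposition~\ref{prop:key} needs $\Gamma$ to be
cyclic. Indeed, an element of $\Z[\Gamma]$ that annihilates $\Z[\Gamma/D]$ for
all subgroups $D\neq1$ vanishes at every non-faithful character, so it is zero
when $\Gamma$ is not cyclic.

The argument also depends on the pole in Lemma~\ref{lem:beta}, which occurs only
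for characters of order $p-1$. It therefore says nothing about the proper
imaginary subfields of $\Q(\zeta_p)$.

\begin{thebibliography}{99}

\bibitem{Amoroso} F.~Amoroso, \emph{Small points on a multiplicative group and
class number problem}, J. Th\'eor. Nombres Bordeaux \textbf{19} (2007), 27--39.

\bibitem{AD} F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in
abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem{EPS} P.~Erd\H{o}s, C.~Pomerance and E.~Schmutz, \emph{Carmichael's
lambda function}, Acta Arith. \textbf{58} (1991), 363--385.

\bibitem{Horie89} K.~Horie, \emph{On the class numbers of cyclotomic fields},
Manuscripta Math. \textbf{65} (1989), 465--477.

\bibitem{Horie92} K.~Horie, \emph{On a ratio between relative class numbers},
Math. Z. \textbf{211} (1992), 505--521.

\bibitem{Horie07} K.~Horie, \emph{Primary components of the ideal class group of
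an Iwasawa-theoretical abelian number field}, J. Math. Soc. Japan \textbf{59}
(2007), 811--824.

\bibitem{Lehmer} D.~H. Lehmer, \emph{Prime factors of cyclotomic class numbers},
Math. Comp. \textbf{31} (1977), 599--607.

\bibitem{LM} D.~H. Lehmer and J.~M. Masley, \emph{Table of the cyclotomic class
numbers $h^*(p)$ and their factors for $200<p<521$}, Math. Comp. \textbf{32}
(1978), 577--582.

\bibitem{MM} J.~M. Masley and H.~L. Montgomery, \emph{Cyclotomic fields with
unique factorization}, J. Reine Angew. Math. \textbf{286/287} (1976), 248--256.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{Multiplicative number
theory I. Classical theory}, Cambridge Studies in Advanced Mathematics, vol.~97,
Cambridge University Press, 2007.

\bibitem{Okazaki} R.~Okazaki, \emph{Inclusion of CM-fields and divisibility of
relative class numbers}, Acta Arith. \textbf{92} (2000), 319--338.

\bibitem{Plans} B.~Plans, \emph{On Noether's rationality problem for cyclic
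groups over $\mathbb Q$}, Proc. Amer. Math. Soc. \textbf{145} (2017), 2407--2409.

\bibitem{Uchida} K.~Uchida, \emph{Class numbers of imaginary abelian number
fields, III}, T\^ohoku Math. J. \textbf{23} (1971), 573--580.

\bibitem{Wash78} L.~C. Washington, \emph{The non-$p$-part of the class number in
a cyclotomic $\Z_p$-extension}, Invent. Math. \textbf{49} (1978), 87--97.

\bibitem{Wash97} L.~C. Washington, \emph{Introduction to cyclotomic fields},
second ed., Graduate Texts in Mathematics, vol.~83, Springer, 1997.

\end{thebibliography}

\end{document}
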